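# Full abstraction for probabilistic PCF with continuous distributions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Probabilistic coherence spaces are fully abstract for PCF with discrete random choice. Finding a counterpart for continuous distributions has been an open problem. We show that the cone models built for this purpose are not fully abstract, and we trace the failure to double-negation elimination at the type of reals. We also construct a model of intuitionistic linear logic that extends s-finite kernels and is fully abstract at all types, for both call-by-name and call-by-value, with recursion.

## 1. Introduction

Ehrhard, Pagani and Tasson [6] proved that probabilistic coherence spaces [4] are fully abstract for discrete probabilistic PCF: two terms have the same denotation exactly when no context distinguishes them. The best results for continuous distributions are as follows.

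- Hamano [10] built a linear exponential comonad on the opposite of the category of s-finite kernels, and recovered probabilistic coherence spaces from its countable part. He left open the closed structure needed to interpret higher-order programs.
- Measurable cones [7] and ω-quasi-Borel spaces [17] give adequate models of higher-order recursive languages. Integrable cones [5] model intuitionistic linear logic and have a free exponential [9]. Geoffroy [8] gives a model with involutive negation.
- Quasi-Borel spaces are fully abstract for name generation at first-order types [15]. A general logical-relations construction gives fully abstract models of effectful calculi without recursion [11]. There are also operational characterisations of contextual equivalence, such as [1].

Crubillé [2] noted in 2018 that no fully abstract model was known for higher-order functions, full recursion and continuous probability together. In 2026 she describes a continuous counterpart of [6] as the long-term hope behind the cone models, and as still open [3, §4].

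Let PPCF be the language of [7], over any set $\mathcal C$ of Borel primitives containing the comparison $<$. Write $\mathcal R$ for its type of reals and $\simeq$ for contextual equivalence.

**Theorem A.** *There is a symmetric monoidal closed category $\mathbf K=\mathbf K_{\mathcal C}$, with countable biproducts and cofree commutative comonoids, such that:*

1. *The biproducts of the unit form the category of countable $[0,\infty]$-matrices. If $\mathcal C$ consists of all Borel functions, the morphisms $\mathbb R^k\to\mathbb R^l$ are exactly the s-finite kernels.*
2. *For PPCF terms of any type, $M\simeq N$ if and only if $[\![M]\!]=[\![N]\!]$ in $\mathbf K$.*
3. *The same holds for call-by-value PPCF.*

**Theorem B.** *There are closed terms $M_1\simeq M_2$, using only the primitive $<$, that have different denotations in measurable cones and in integrable cones, with either the stable or the analytic exponential.*

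Proposition 11 extends Theorem B to every linear-logic model in which the reals are a retract of their double dual, under two mild hypotheses. This explains why $\mathbf K$ is not $*$-autonomous. Proposition 12 shows that the call-by-name ω-quasi-Borel model also fails.

**The idea.** Consider a program that samples $a$, calls $f(a)$, and diverges if the answer equals $a$. Its final test has no effect against any answer fixed in advance, but it does against the identity. So a model must let inputs depend on earlier outputs. Cones allow too many such dependencies. We show that the right ones are described by acyclicity and a dominator condition on a finite graph.

That condition is a version, with sharing, of Lamarche's criterion for essential nets [13]. The exponential follows [12, 14]. Extracting a linear test as a coefficient of a power series is the method of [6].

A morphism of $\mathbf K$ is a family of measures on Euclidean spaces, indexed by finite first-order feedback rules. No quotient by program contexts is taken. We make no claim about the contextual preorder or about unbounded scoring.

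## 2. The language

Types are $T::=\mathcal R\mid T\to T$. Terms are
$$x\mid\lambda x.M\mid MN\mid YM\mid r\mid f(M_1,\dots,M_n)\mid \mathsf{ifz}(L,M,N)\mid\mathsf{sample}\mid \mathsf{let}\ x=M\ \mathsf{in}\ N,$$
with $r\in\mathbb R$ and $f\in\mathcal C$. The last five forms and their immediate subterms have type $\mathcal R$. The term $\mathsf{sample}$ draws uniformly from $[0,1]$, and $\mathsf{let}$ evaluates $M$ once. The conditional selects $M$ when $L$ returns $0$. The comparison returns $1$ for true and $0$ for false. Put $\mathsf{loop}=Y(\lambda x.x)$.

Call-by-name reduction is a Markov chain [7]. For closed $M:\mathcal R$, let $\mathrm{Op}(M)$ be the subprobability distribution of the resulting numeral. For an evaluation context $E$ with a hole of type $\mathcal R$, the Markov property gives
$$\mathrm{Op}(E[M])=\int \mathrm{Op}(E[r])\,\mathrm{Op}(M)(dr).\tag{1}$$
We write $M\simeq N$ if $\mathrm{Op}(C[M])=\mathrm{Op}(C[N])$ for every closing context $C$ of type $\mathcal R$.

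## 3. Arenas and wirings

An **arena** is defined inductively as
$$A=(k;(A_1,B_1),\dots,(A_n,B_n)),\qquad k,n\ge0,$$
where the $A_i,B_i$ are arenas. It describes $k$ reals together with $n$ functions, each to be used once. The tensor of two arenas adds the dimensions and concatenates the lists. Put
$$I=(0;\,),\qquad R=(1;\,),\qquad A\multimap B=(0;(A,B)).$$

The **ports** of $A$ are its root, which carries a value in $\mathbb R^k$, and the ports of all $A_i,B_i$. The root has $n$ **slots** $(a_i,b_i)$. The argument port $a_i$ is the root of $A_i$, and the result port $b_i$ is the root of $B_i$.

For a pair $A\to B$, make the root of $B$ positive and the root of $A$ negative. In a slot $(a,b)$ of a port $v$, give $b$ the sign of $v$ and $a$ the opposite sign.

A **wiring** on $A\to B$ is a directed graph on these ports with the following edges:

- $p\to b$, for each slot $(a,b)$ of a positive port $p$;
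- $b\to a$ and $b\to n$, for each slot $(a,b)$ of a negative port $n$;
- any set of edges $p\to n$ from positive to negative ports, for which we say that $p$ **reads** $n$.

Call the root of $B$ the *source*. A vertex $u$ *dominates* $v$ if every path from the source to $v$ contains $u$. A wiring is **correct** if:

- **(W1)** it is acyclic;
- **(W2)** every port is reachable from the source;
- **(W3)** $b$ dominates $a$, for each slot $(a,b)$ of a positive port.

Condition (W3) says that the argument of a function can influence the outside only through that function's result.

**Lemma 1.**

1. *The copycat wiring on $A\to A$, in which each positive port reads its twin, is correct.*
2. *Gluing correct wirings on $A\to B$ and $A'\to B'$ along their positive roots and along their negative roots gives a correct wiring on $A\otimes A'\to B\otimes B'$.*
3. *A correct wiring on $C\otimes A\to B$ gives one on $C\to(A\multimap B)$, and conversely, without losing any read.*

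*Proof.* (1) Use induction on $A$. Let $p,n$ be the two roots. The graph consists of $p\to n$ and, for each slot, the copycat graphs on $B_i$ and $A_i$, joined by $p\to b_i^+$, $b_i^-\to n$ and $b_i^-\to a_i^+$. The $B_i$ block is entered only at $b_i^+$. The $A_i$ block is entered only at $a_i^+$, from the $B_i$ block. All three conditions follow.

(2) The positive roots have no incoming edges and the negative roots have no outgoing edges. So gluing creates no new paths.

(3) Let $b$ be the root of $B$. Split the negative root into the roots $c$ of $C$ and $a$ of $A$, duplicating its incoming reads. Let $b$ read both, and add a new source $r$ with the single edge $r\to b$. This is correct. Conversely, contract $r\to b$, which is the only edge into $b$, and identify the sinks $c$ and $a$. No cycle is created and paths from the source lift to the old graph, so correctness is preserved. ∎

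Now take correct wirings $G$ on $A\to B$ and $H$ on $B\to C$. Each port $v$ of $B$ occurs once with each sign, as $v^+$ and $v^-$. Call these vertices *internal* and the others *external*. The **flow graph** consists of the reads of $G$ and $H$ and all edges $v^-\to v^+$.

**Lemma 2.** *The flow graph is acyclic. There is a correct wiring on $A\to C$ in which $p$ reads $n$ whenever the flow graph has a path from $p$ to $n$.*

*Proof.* Let $o$ be the root of $B$. Start from $G\cup H\cup\{o^-\to o^+\}$, with the root of $C$ as source. This graph satisfies (W1)–(W3), and every positive vertex other than the source has exactly one incoming edge.

Process the slots of $B$ from the root downwards. We maintain these properties, except that (W3) is dropped for each slot once it is processed.

Let $(a,b)$ be a slot of $v$, with $v^-\to v^+$ already present. The graph contains
$$b^-\to v^-\to v^+\to b^+\qquad\text{and}\qquad b^-\to a^+.$$

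*Step 1: replace $v^+\to b^+$ by $b^-\to b^+$.* The new edge abbreviates an old path, so no cycle appears. By acyclicity, no old path to $b^-$ uses the deleted edge. Thus $b^+$, and hence every vertex, remains reachable.

Expanding the new edge in a path adds only $v^-$ and $v^+$. Neither is the dominator in a remaining instance of (W3): the first is negative, and if the second is a result port, its slot has been processed. So (W3) persists.

*Step 2: replace $b^-\to a^+$ by $a^-\to a^+$.* Before this step, every path from the source to $a^-$ passes through $b^+$, and so uses $b^-\to b^+$. It therefore avoids $b^-\to a^+$, the only edge into $a^+$. Since $a^+$ is reachable, there is no path from $a^+$ to $a^-$. So the replacement preserves acyclicity and reachability.

A path from the source that uses the new edge contains a segment
$$b^-\to b^+\to\cdots\to a^-\to a^+.$$
Replacing that segment by $b^-\to a^+$ gives an old path on a subset of the vertices. So (W3) persists.

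The final graph $L$ contains the flow graph, which is therefore acyclic. Every edge of $L$ between an external and an internal vertex is a read. Let an external positive port $p$ read an external negative port $n$ when $L$ has a path from $p$ to $n$ whose intermediate vertices are all internal. The paths of this wiring are exactly the sequences of external vertices along paths of $L$. Hence it is correct. It contains the required reads, because a flow path has no external intermediate vertex. ∎

## 4. The category K

### Nets

Let $X^-$ be the product of the value spaces of the negative ports of $A\to B$. A **net** $A\to B$ consists of:

- a standard Borel probability space $\Omega$;
- a Borel weight $w:\Omega\times X^-\to[0,\infty]$;
- for each positive port $p$, an output function $f_p$ from $\Omega\times X^-$ to the value space of $p$.

We require that, for some correct wiring, each coordinate of each $f_p$ is built by composing functions in $\mathcal C$ from Borel functions of $\omega\in\Omega$ and coordinates of ports that $p$ reads. When $\mathcal C$ contains all Borel functions, this just says that $f_p$ is Borel and depends only on $\omega$ and those ports.

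The wiring is not part of the data. We identify nets that differ by an isomorphism of $\Omega$, and use $0\cdot\infty=0$.

To compose $\sigma:A\to B$ and $\tau:B\to C$, work on the product probability space. Each port of $B$ is assigned a value by exactly one of the two nets. By Lemma 2 these equations are acyclic, so they have a unique solution, obtained by substitution. Insert it in the external outputs and multiply the weights. Lemma 2 shows that the result is a net.

Lemma 1 supplies identities, symmetries, tensor products and currying. Composition is associative because both bracketings solve the same system of equations. The other symmetric monoidal laws and the naturality of currying hold for the same reason: copycat equations only rename values, and currying only regroups them. So nets form a symmetric monoidal closed category. The same is true of countable formal sums of nets, with all operations extended multilinearly.

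### Outcomes

A **probe** on $A$ is a net $\varphi:A\to I$ with trivial probability space and weight $1$.

Run a net $\sigma:I\to A$ against $\varphi$. This gives a tuple $x(\omega)$ of values at the positive ports of $\sigma$, and a weight $w(\omega)$. The **outcome** is the measure
$$\sigma[\varphi](U)=\mathbb E\,[\,w\cdot 1_U(x)\,].$$
Outcomes of formal sums are added. The outcomes of $\sigma:A\to B$ are those of its name $I\to(A\multimap B)$.

**Lemma 3.** *Equality of all outcomes is preserved by composition, tensor, currying, uncurrying and countable sums.*

*Proof.* Call $\mathbb E\,w$ the total weight of a net $I\to I$. For any net $\tau:A\to I$, fixing its random parameter $\omega$ and dropping its weight gives a probe $\varphi_\omega$. By Tonelli's theorem, $\tau\sigma$ has total weight
$$\iint w_\tau(\omega,x)\,\sigma[\varphi_\omega](dx)\,d\omega.$$
Conversely, $\sigma[\varphi](U)$ is the total weight of $\tau\sigma$, where $\tau$ is $\varphi$ with weight $1_U$.

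So two points have the same outcomes exactly when they have the same total weight against every net $\tau$. This relation is preserved by postcomposition and by sums. In a symmetric monoidal closed category, the name of a composite, tensor or transpose of $\sigma$ is obtained from the name of $\sigma$ by postcomposition with a morphism independent of $\sigma$. ∎

Let $\mathbf K_0(A,B)$ be the set of outcome families $\varphi\mapsto\sigma[\varphi]$ of countable sums of nets. By Lemma 3, $\mathbf K_0$ is symmetric monoidal closed. Its operations preserve countable sums and scalars in each argument.

Let $\mathbf K$ be obtained from $\mathbf K_0$ by adjoining countable biproducts and then splitting idempotents. In the first step, objects are countable families of arenas and morphisms are matrices. Both standard constructions preserve the closed structure and the sums.

**Proof of Theorem A(1).** In a probe on $R^{\otimes k}\multimap R^{\otimes l}$, the argument port cannot read the result port, by (W1). So the probe is a constant $x\in\mathbb R^k$, and the outcomes of a net form the kernel
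$$(x,U)\mapsto \mathbb E\,[\,w(\omega,x)\,1_U(f(\omega,x))\,].$$
This kernel is s-finite [16], that is, a countable sum of bounded kernels, because $w$ is a countable sum of functions bounded by $1$. Composition and tensor are those of kernels, by Tonelli's theorem.

Conversely, by the randomisation lemma, every probability kernel between Euclidean spaces is the law of $f(\omega,x)$ for a Borel $f$ and a uniform $\omega$. So all s-finite kernels occur when $\mathcal C$ contains all Borel functions. Finally, $\mathbf K(I,I)=[0,\infty]$, which gives the statement about matrices. ∎

### The exponential

We use the following result [12, §II], which is based on [14]. Suppose a symmetric monoidal closed category has countable biproducts, and the equalisers $S^nA$ of the permutations of $A^{\otimes n}$ exist and are preserved by tensoring. Then
$$!A=\bigoplus_n S^nA$$
is the cofree commutative comonoid on $A$, and the category is a model of intuitionistic linear logic.

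In $\mathbf K$ these equalisers are the splittings of the idempotents $\frac1{n!}\sum_\pi\pi$, so the result applies.

Write $\Delta_n$ for $n$-fold comultiplication and $\mathrm{der}:{!A}\to A$ for dereliction. The map
$$d_n=\mathrm{der}^{\otimes n}\Delta_n:{!A}\to A^{\otimes n}$$
is the projection to $S^nA$ followed by its inclusion. Let $u_n:A^{\otimes n}\to{!A}$ be $n!$ times the retraction onto $S^nA$ followed by its injection. Then $u_n$ is invariant under permutations, and
$$\mathrm{id}_{!A}=\sum_n\frac1{n!}u_nd_n,\qquad f^!=\sum_n\frac1{n!}\,u_n f^{\otimes n}\Delta_n.\tag{2}$$
Here $f:C\to A$ has a commutative comonoid as domain, and its promotion $f^!$ is the unique comonoid morphism with $\mathrm{der}\,f^!=f$. The second formula follows from the first, since $d_nf^!=f^{\otimes n}\Delta_n$.

Call $(f_n)$ a *chain* if $f_{n+1}=f_n+g_n$ for some $g_n$. Its *limit* is $f_0+\sum_n g_n$. The outcomes of the limit are the suprema of those of the $f_n$, so it does not depend on the choice of the $g_n$. Composition, tensor, currying and sums preserve chains and limits. By (2), so does promotion.

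Below we use the linear λ-calculus as notation for morphisms. Variables of comonoid type may be copied and discarded.

## 5. Interpretation and adequacy

Use the standard call-by-name interpretation
$$[\![\mathcal R]\!]=R,\qquad [\![T\to U]\!]={![\![T]\!]}\multimap[\![U]\!],$$
in which a free variable of type $T$ has semantic type $![\![T]\!]$. Write $m\cdot x=m(x^!)$ for application.

- $[\![YM]\!]$ is the limit of $y_0=0$, $y_{n+1}=[\![M]\!]\cdot y_n$.
- Numerals, primitives and $\mathsf{sample}$ are interpreted by the corresponding kernels.
- $[\![\mathsf{ifz}(L,M,N)]\!]=\chi_{=0}([\![L]\!])\otimes[\![M]\!]+\chi_{\ne0}([\![L]\!])\otimes[\![N]\!]$, where the $\chi:R\to I$ are indicator weights.
- $R$ is a commutative comonoid under copying and discarding. Put $h=(\mathrm{id}_R)^!:R\to{!R}$. The term $\mathsf{let}\ x=M\ \mathsf{in}\ N$ is interpreted by supplying $h[\![M]\!]$ for $x$ in $[\![N]\!]$.

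Since $\delta_r:I\to R$ is a comonoid morphism, $h\delta_r=\delta_r^!$. So once the other free variables are instantiated, $\mathsf{let}$ denotes
$$\int[\![N]\!](\delta_r^!)\,[\![M]\!](dr).$$

Define a relation between points of $[\![T]\!]$ and closed terms of type $T$:

- $x\lhd_{\mathcal R}M$ if $x\le\mathrm{Op}(M)$ as measures;
- $m\lhd_{T\to U}M$ if $m\cdot x\lhd_U MN$ whenever $x\lhd_TN$.

**Proposition 4.** *Every closed term satisfies $[\![M]\!]\lhd M$. If $M:\mathcal R$, then $[\![M]\!]=\mathrm{Op}(M)$.*

*Proof.* By induction on types, $\{x:x\lhd M\}$ contains $0$, is closed under limits, and depends only on the measures $\mathrm{Op}(MN_1\cdots N_k)$.

Now induct on open terms, substituting related points and terms for the variables. Variables and application are immediate. Abstraction uses invariance of $\mathrm{Op}$ under head β-reduction. For $YM$, induction on $n$ gives $y_n\lhd YM$, and we pass to the limit. The ground constructs follow from (1) and monotonicity of integration. This proves the first statement, and hence $[\![M]\!]\le\mathrm{Op}(M)$.

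Deterministic reduction steps preserve denotations. An evaluation context with a real hole is linear in that hole, so it denotes a kernel. Thus
$$[\![E[\mathsf{sample}]]\!]=\int_0^1[\![E[r]]\!]\,dr.$$
Denotations depend measurably on the numerals in a term: replace the numerals by variables and precompose with copies of $h$ to obtain a kernel. If $M_n$ is the state after $n$ reduction steps, it follows that
$$[\![M]\!](U)=\mathbb E\,[\![M_n]\!](U)\ge\Pr(M_n\text{ is a numeral in }U).$$
Let $n\to\infty$. ∎

The interpretation is compositional, so $[\![M]\!]=[\![N]\!]$ implies $M\simeq N$.

Define the **bounded** points as follows. $P(\mathcal R)$ is the set of subprobability measures, and $m\in P(T\to U)$ if $m\cdot x\in P(U)$ for all $x\in P(T)$. These sets contain $0$ and are closed under limits. The same induction on terms shows that closed terms denote bounded points.

## 6. Full abstraction

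### 6.1 Every probe is a linear program

Fix a probe $\varphi:A\to I$ and a correct wiring for it. A **body** is the source or a positive result port. A **call** is a negative result port. The dominators of a vertex are linearly ordered by domination. So each call has a closest dominating body, which we name its **home**.

For a negative port $n$, let $\langle n\rangle$ be a pattern binding one real variable for each coordinate of $n$ and one linear variable $y_c$ for each slot $(a,c)$ of $n$. For a positive port $p$ with slots $(a_i,b_i)$, and for a body $b$, define
$$V_p=\big(f_p;\ \lambda\langle a_1\rangle.t_{b_1},\dots,\lambda\langle a_n\rangle.t_{b_n}\big),$$
$$t_b=\mathsf{let}\ \langle c_1\rangle=y_{c_1}V_{a'_1}\ \mathsf{in}\ \cdots\ \mathsf{let}\ \langle c_m\rangle=y_{c_m}V_{a'_m}\ \mathsf{in}\ V_b.$$
Here $c_1,\dots,c_m$ are the calls with home $b$, and $(a'_j,c_j)$ are their slots. They are listed so that $c'$ precedes $c$ whenever there is a path from $c$ to $c'\ne c$. This is possible by (W1).

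**Lemma 5.** *The term $t_{\mathrm{source}}$ is well formed in the context given by the pattern of the root of $A$, and it denotes $\varphi$.*

*Proof.* Give each call its home as parent. Give each positive port other than the source its unique predecessor as parent. A parent strictly dominates its child, so this defines a tree. It is the syntax tree of the term. In particular, each call and each positive port occurs once, so each linear variable is used once. By induction along this tree, the bodies dominating $v$ are exactly those $b$ for which $v$ occurs inside $t_b$.

A variable of $\langle n\rangle$ is used at $v$ only if there is an edge $v\to n$. Every strict dominator of $n$ then dominates $v$. There are three cases.

- If $n$ is the root of $A$, its pattern is the outer context.
- If $(n,b)$ is a slot of a positive port, then $b$ dominates $n$ by (W3). So $v$ occurs inside $t_b$, under $\lambda\langle n\rangle$.
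- If $n$ is a call with home $b$, then $v$ occurs inside $t_b$. It lies either in the final $V_b$ or in the clause of a call $c$ with home $b$. In the second case there is a path from $c$ through $v$ to $n$, so $n$ precedes $c$.

Thus every variable is in scope. Application and abstraction only copy values between ports, so the term assigns $f_p$ to each positive port $p$. ∎

A *box* $Q$ is a product of intervals $(-\infty,q)$ with $q\in\mathbb R\cup\{\infty\}$. Giving $\varphi$ the weight $1_Q$ amounts to placing a guard $x<q$ after the binding of each real variable. We omit the guard when $q=\infty$. Applied to a point $\sigma$ of $A$, the guarded term gives the scalar $\sigma[\varphi](Q)$.

### 6.2 Types decompose into arenas

Write $T=T_1\to\cdots\to T_k\to\mathcal R$, and identify $[\![T]\!]$ with $\big(\bigotimes_i{![\![T_i]\!]}\big)\multimap R$.

A **shape** $s$ of $T$ consists, for each $i$, of a finite list $s_{i1},\dots,s_{in_i}$ of shapes of $T_i$. Its arena is
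$$|s|=\Big(\bigotimes_{i,j}|s_{ij}|\Big)\multimap R.$$
Define $p_s:[\![T]\!]\to|s|$ and $e_s:|s|\to[\![T]\!]$ by induction on $T$:
$$p_s=\Big(\bigotimes_i\big(u_{n_i}\circ\textstyle\bigotimes_j e_{s_{ij}}\big)\Big)\multimap R,\qquad e_s=\Big(\bigotimes_i\big((\textstyle\bigotimes_j p_{s_{ij}})\circ d_{n_i}\big)\Big)\multimap R.$$
By (2) and induction,
$$\mathrm{id}_{[\![T]\!]}=\sum_s\gamma_s\,e_sp_s,\qquad \gamma_s=\prod_i\frac1{n_i!}\prod_j\gamma_{s_{ij}}.\tag{3}$$
So a point $m$ of $[\![T]\!]$ is determined by the measures $(p_sm)[\varphi]$.

### 6.3 Linear programs are coefficients of PPCF programs

For $\theta_j\ge0$ with $\sum_j\theta_j\le1$, let $\sum_j\theta_jN_j$ be the term that runs $N_j$ with probability $\theta_j$ and otherwise diverges. It is definable at every type from $\mathsf{sample}$, $<$, $\mathsf{loop}$ and η-expansion. It denotes $\sum_j\theta_j[\![N_j]\!]$.

Consider terms built with such sums, using a different parameter for every summand. All other constructs are multilinear, apart from the promotion of arguments, which is given by (2). So the denotation of such a term $N$ expands as a power series in its parameters, with morphisms as coefficients.

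Let $\mathrm{lin}\,N$ be the coefficient of the product of all parameters of $N$, each to the first power. Disjoint subterms have disjoint parameters, so $\mathrm{lin}$ commutes with the multilinear constructs. Moreover,
$$\mathrm{lin}\Big(\sum_{j=1}^n\theta_jN_j\Big)^!=u_n\,(\mathrm{lin}\,N_1\otimes\cdots\otimes\mathrm{lin}\,N_n)\,\Delta_n.\tag{4}$$
Indeed, only degree $n$ in (2) contributes, and each summand must be chosen once. The $n!$ orders give equal contributions, which cancels the factor $1/n!$.

**Lemma 6.** *Given a shape $s$ of $T$, a probe $\varphi$ on $|s|$ and a box $Q$, there are closed parametrised terms $B_i:T_i$ and an interval $J$ such that, for every point $m$ of $[\![T]\!]$,*
$$\mathrm{lin}\,(m\cdot[\![B_1]\!]\cdots[\![B_k]\!])(J)=(p_sm)[\varphi](Q).$$

*Proof.* For arenas of shapes, the terms of Lemma 5 are built from abstractions and bodies of the forms
$$\beta=\lambda(y_{ij}).t,\qquad t::=\mathsf{let}\ x=y(\beta_{ij})\ \mathsf{in}\ t\ \mid\ g,$$
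where $g$ is a $\mathcal C$-expression in real variables and constants. Each $\mathsf{let}$ may carry a guard. Translate them into PPCF as follows.

- $(\lambda(y_{ij}).t)^\circ=\lambda z_1\dots z_k.\,t^\circ$. We say that $y_{ij}$ *belongs to* $z_i$.
- A call $y(\beta_{ij})$, with $y$ belonging to $z$, becomes
$$z\,\Big(\sum_j\theta_{1j}\beta_{1j}^\circ\Big)\cdots\Big(\sum_j\theta_{kj}\beta_{kj}^\circ\Big),$$
with fresh parameters.
- A guard $x<q$ before $t$ becomes $\mathsf{ifz}(x<q,\mathsf{loop},t^\circ)$.
- Expressions and $\mathsf{let}$ are unchanged.

Let $\hat t$ and $\hat\beta$ be obtained by replacing each free linear variable $y$ by $p_{s'}(\mathrm{der}\,z)$, where $y$ has shape $s'$ and belongs to $z$. We prove by simultaneous induction that
$$\mathrm{lin}\,t^\circ=\hat t,\qquad \mathrm{lin}\,\beta^\circ=e_{s'}(\hat\beta)\quad\text{for $\beta$ of shape $s'$}.\tag{5}$$
On the left, real variables are supplied through $h$. This is a comonoid morphism with $\mathrm{der}\,h=\mathrm{id}$, so copying, discarding and reading these variables agree on the two sides. That handles expressions, guards and $\mathsf{let}$.

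For a call, (4) and the induction hypothesis give
$$(\mathrm{der}\,z)\Big(u_{n_1}\big(\textstyle\bigotimes_je_{s'_{1j}}\hat\beta_{1j}\big),\dots,u_{n_k}\big(\bigotimes_je_{s'_{kj}}\hat\beta_{kj}\big)\Big).$$
By the definition of $p_{s'}$, this is $p_{s'}(\mathrm{der}\,z)(\hat\beta_{ij})$.

For an abstraction, $\mathrm{lin}\,\beta^\circ=\lambda z_1\dots z_k.\,\hat t$. Each $y_{ij}$ occurs exactly once in $t$. So $\hat t$ supplies the tuple $(y_{i1},\dots,y_{in_i})$ with $(\bigotimes_jp_{s'_{ij}})\,d_{n_i}z_i$. This is $e_{s'}(\hat\beta)$, which proves (5).

At the top level of the probe, only one linear variable $y$ is in scope, and results bind only real variables. So the guarded probe consists of one call $y(\beta_{ij})$, followed by a guard that its result lies in an interval $J$. Put $B_i=\sum_j\theta_{ij}\beta_{ij}^\circ$. The calculation for a call, with $m$ in place of $\mathrm{der}\,z$, gives the result. ∎

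### 6.4 Separation

**Theorem 7.** *If $m,m'\in P(T)$ agree on the denotations of all tuples of closed arguments, then $m=m'$.*

*Proof.* Fix $s,\varphi,Q$ and apply Lemma 6. The expressions
$$(m\cdot[\![B_1]\!]\cdots[\![B_k]\!])(J)\qquad\text{and}\qquad(m'\cdot[\![B_1]\!]\cdots[\![B_k]\!])(J)$$
are power series with coefficients in $[0,\infty]$. For all small positive parameters, they are equal and at most $1$. Hence their coefficients are finite, they converge near $0$, and their coefficients agree.

Thus $(p_sm)[\varphi]$ and $(p_sm')[\varphi]$ are finite and equal on every box. Boxes include the whole space, are closed under intersection, and generate the Borel sets. So the two measures are equal. This holds for all $\varphi$ and $s$, so $m=m'$ by (3). ∎

**Proof of Theorem A(2).** One direction was proved in Section 5. Suppose $M\simeq N$. By abstracting their free variables, we may assume that they are closed. Proposition 4 shows that their denotations agree on all definable arguments. Theorem 7 gives $[\![M]\!]=[\![N]\!]$. ∎

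Theorem 7 also shows that the model is extensional: an element of $P(T\to U)$ is determined by the function $P(T)\to P(U)$ that it induces. Its proof gives a purely operational statement as well.

**Corollary 8.** *Inequivalent closed terms are separated by arguments whose only recursion is $\mathsf{loop}$ and whose only randomness is finite choice with fixed probabilities.*

## 7. Call-by-value

Values are now $x$, $r$, $\lambda x.M$ and $\mathsf{rec}\,g\,x.M$. The last replaces $Y$. We allow $\mathsf{let}$ and the branches of $\mathsf{ifz}$ at all types. Evaluation is left to right, and arguments are evaluated before calls. Take $\mathsf{loop}=(\mathsf{rec}\,g\,x.\,g\,x)\,0$.

Put
$$[\![\mathcal R]\!]=R,\qquad [\![T\to U]\!]={!([\![T]\!]\multimap[\![U]\!])}.$$
Every type is a commutative comonoid, and a variable of type $T$ has semantic type $[\![T]\!]$. Interpret

- $\lambda x.M$ by $(\lambda x.[\![M]\!])^!$;
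- $MN$ by $(\mathrm{der}\,[\![M]\!])([\![N]\!])$;
- $\mathsf{rec}\,g\,x.M$ by $y^!$, where $y$ is the limit of $y_0=0$, $y_{n+1}=\lambda x.[\![M]\!][y_n^!/g]$;
- $\mathsf{let}$ by composition, and the other constructs as before.

**Adequacy.** Values denote comonoid morphisms, so substitution of values is interpreted by composition. The second half of the proof of Proposition 4 therefore gives $\mathrm{Op}(M)\le[\![M]\!]$ again.

For the converse, we use a standard biorthogonal logical relation. Define $\lhd$ on closed values and $\unlhd$ on closed terms by induction on types.

- At type $\mathcal R$, the related pairs are $\delta_r\lhd r$.
- At a function type, $x^!\lhd V$ if $x(v)\unlhd VW$ whenever $v\lhd W$.
- A morphism $k:[\![T]\!]\to R$ and an evaluation context $E$ form a *good pair* if $kv\le\mathrm{Op}(E[V])$ whenever $v\lhd V$.
- $x\unlhd M$ if $kx\le\mathrm{Op}(E[M])$ for every good pair $(k,E)$.

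The relation $\unlhd$ contains $\lhd$, relates $0$ to every term, and is closed under limits and deterministic expansion.

It also respects sequencing. Suppose that $x\unlhd M$, and that $fv\unlhd E'[V]$ whenever $v\lhd V$. Then $fx\unlhd E'[M]$, because $(kf,E[E'])$ is good whenever $(k,E)$ is.

Sampling is related to its denotation, since for every good pair
$$k[\![\mathsf{sample}]\!]=\int_0^1k\delta_r\,dr\le\mathrm{Op}(E[\mathsf{sample}]).$$
Induction on terms now gives $[\![M]\!]\unlhd M$, with an inner induction on $n$ for $\mathsf{rec}$. The good pair $(\mathrm{id}_R,[\,])$ gives $[\![M]\!]\le\mathrm{Op}(M)$.

**Proof of Theorem A(3).** By adequacy and compositionality, equal denotations imply equivalence. For the converse, it suffices to treat closed terms, since abstraction is injective on denotations.

The type $\mathcal R$ now has one shape, with arena $R$ and $p=e=\mathrm{id}$. A shape of $T\to U$ is a list $s=((s_i,s_i'))_{i\le n}$ of pairs of shapes of $T$ and $U$. Put
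$$|s|=\bigotimes_i(|s_i|\multimap|s_i'|),\qquad p_s=\Big(\bigotimes_i(e_{s_i}\multimap p_{s_i'})\Big)d_n,\qquad e_s=u_n\bigotimes_i(p_{s_i}\multimap e_{s_i'}).$$
By (2), the identity in (3) holds with $\gamma_s=\frac1{n!}\prod_i\gamma_{s_i}\gamma_{s_i'}$.

Take a guarded probe on $|s|$, written as in Lemma 5. Each port of $|s|$ has a PPCF type. Translate the probe as follows.

- A pattern $\langle n\rangle$ becomes one variable $z_n$ of that type.
- A call $y_cV$, where $c$ is in a slot of $n$, becomes $z_nV^\circ$.
- A real tuple becomes its expression.
- A tuple $(\lambda\langle a_i\rangle.t_i)_i$ becomes $\lambda z.\sum_i\theta_i\,t_i^\circ[z/z_{a_i}]$, with fresh parameters.
- Guards and $\mathsf{let}$ are translated as before. The final empty tuple becomes $0$.

Let a hat now replace the free variable for slot $i$ of $n$ by $(e_{s_i}\multimap p_{s_i'})(\mathrm{der}\,z_n)$. Each such variable is used once. So these replacements together supply the whole pattern $\langle n\rangle$ with $p(z_n)$, where we omit shape indices.

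Induction gives
$$\mathrm{lin}\,V^\circ=e(\hat V),\qquad\mathrm{lin}\,t^\circ=e(\hat t),$$
with $e=\delta_0$ at the final result. For a tuple of abstractions, (4) gives
$$u_n\bigotimes_i\lambda z.\,e\big(\hat t_i[p(z)/\langle a_i\rangle]\big)=e(\hat V).$$
For a call, the pattern $\langle c\rangle$ receives $p\big((\mathrm{der}\,z_n)(e\hat V)\big)=\hat y_c\hat V$. The other cases are immediate.

Let $o$ be the root of $|s|$. The termination probability of
$$\mathsf{let}\ z_o=M\ \mathsf{in}\ t_{\mathrm{source}}^\circ$$
is therefore a power series whose coefficient $\mathrm{lin}$ is $(p_s[\![M]\!])[\varphi](Q)$. If $M\simeq N$, the proof of Theorem 7 applies unchanged and gives $[\![M]\!]=[\![N]\!]$. ∎

**Example.** Suppose $\mathcal C$ contains equality. The privacy equation studied in [15] is
$$\mathsf{let}\ a=\mathsf{sample}\ \mathsf{in}\ \lambda x.(x=a)\ \simeq\ \lambda x.0.$$
It can be checked directly in $\mathbf K$. A probe run against the right side supplies finitely many fixed arguments. For every $a$ outside this finite set, the same values solve the equations for the left side. Solutions are unique, so the outcomes agree.

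## 8. Why the earlier models fail

We return to call-by-name. Define
$$\mathsf{apart}(z,a)=\mathsf{ifz}(z<a,\ \mathsf{ifz}(a<z,\mathsf{loop},0),\ 0).$$
This returns $0$ if $z\ne a$ and diverges otherwise. Put
$$\begin{aligned}
H_a&=\lambda k^{\mathcal R\to\mathcal R}.\ \mathsf{let}\ z=k\,a\ \mathsf{in}\ 0,\\
M_1&=\lambda F.\ \mathsf{let}\ a=\mathsf{sample}\ \mathsf{in}\ \mathsf{let}\ z=F\,H_a\ \mathsf{in}\ \mathsf{apart}(z,a),\\
M_2&=\lambda F.\ \mathsf{let}\ a=\mathsf{sample}\ \mathsf{in}\ \mathsf{let}\ z=F\,H_a\ \mathsf{in}\ 0.
\end{aligned}$$
Here $F:((\mathcal R\to\mathcal R)\to\mathcal R)\to\mathcal R$. The function $H_a$ shows $a$ to a callback and discards the answer. The two terms differ only if $F$ can nevertheless return $a$.

**Lemma 9.** *$M_1\simeq M_2$, even when contexts may use all Borel functions.*

*Proof.* If $x\lhd K$, then $x\cdot\delta_a\le\mathrm{Op}(Ka)$ has mass at most $1$. Hence $[\![H_a]\!]\lhd\lambda k.0$ for every $a$. For any closed $F$, Proposition 4 gives
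$$\mathrm{Op}(FH_a)\le\mathrm{Op}(F(\lambda k.0)).$$
The right side does not depend on $a$ and has only countably many atoms. So $\mathrm{Op}(FH_a)(\{a\})=0$ for almost every $a$. Thus $\mathrm{Op}(M_1F)=\mathrm{Op}(M_2F)$ for all closed $F$. Theorem 7 gives $[\![M_1]\!]=[\![M_2]\!]$, and hence $M_1\simeq M_2$. ∎

### Cones

We use the following facts about the three models of [5, 7].

- $\mathcal R$ denotes the cone of finite measures, whose measurable paths are the bounded kernels. The construct $\mathsf{let}$ is integration over Dirac measures.
- A function type denotes the cone of bounded, measurable, stable (or analytic) maps on the unit ball. Sums, increasing suprema and integrals are pointwise. The order is $f\le g$ if $g=f+f'$ for some $f'$ in the cone.
- Analytic maps are stable. A stable map preserves increasing suprema, and its iterated finite differences $\Delta g(x;v_1,\dots,v_n)$ are nonnegative inside the unit ball.
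- A linear, ω-continuous, measurable, integral-preserving map of norm at most $1$ is a morphism.

**Lemma 10.** *Each of the three models has a morphism $\ell:[\![(\mathcal R\to\mathcal R)\to\mathcal R]\!]\to[\![\mathcal R]\!]$ with $\ell([\![H_a]\!])=\delta_a$ for all $a$.*

*Proof.* For Borel $U\subseteq\mathbb R$, let $k_U(\mu)=\mu(U)\delta_0$. This lies in the unit ball of $[\![\mathcal R\to\mathcal R]\!]$. Given $f$, put $g(k)=f(k)(\mathbb R)$ and
$$D_f(k)=\lim_n2^n\big(g(2^{-n}k)-g(0)\big),\qquad \ell(f)(U)=D_f(k_U).$$
Second differences are nonnegative, so the sequence decreases. Hence $0\le D_f(k)\le g(k)-g(0)$.

Let $k+k'$ lie in the unit ball and let $N=2^n$. Telescoping and nonnegativity of third differences give
$$\Delta g(0;k,k')=\sum_{i,j<N}\Delta g\Big(\frac{ik+jk'}N;\frac kN,\frac{k'}N\Big)\ge N^2\,\Delta g\Big(0;\frac kN,\frac{k'}N\Big).$$
So $N\,\Delta g(0;k/N,k'/N)\to0$, which says that $D_f(k+k')=D_f(k)+D_f(k')$. Thus $\ell(f)$ is finitely additive. If $U_n\uparrow U$, then
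$$\ell(f)(U\setminus U_n)\le g(k_{U\setminus U_n})-g(0)\le g(k_U)-g(k_{U_n})\to0.$$
So $\ell(f)$ is a measure, of mass at most $f(k_{\mathbb R})(\mathbb R)\le\|f\|$.

The map $\ell$ is linear. If $f_n\uparrow f$, write $f=f_n+f_n'$. The mass of $\ell(f_n')$ is at most $f_n'(k_{\mathbb R})(\mathbb R)\to0$, so $\ell$ is ω-continuous. Its defining limit shows that it preserves measurable paths. Dominated convergence shows that it preserves integrals.

Finally, $[\![H_a]\!](tk_U)=t\,1_U(a)\,\delta_0$ for $0\le t\le1$, so $\ell([\![H_a]\!])=\delta_a$. ∎

**Proof of Theorem B.** We have $[\![M_1]\!](\ell)=0$ and $[\![M_2]\!](\ell)=\delta_0$, while $M_1\simeq M_2$ by Lemma 9. ∎

Exact comparison is not the cause of the failure. One can also implement $\mathsf{apart}(z,a)$ by tossing a coin of bias $\min(1,|z-a|)$ until it succeeds.

### Classical linear logic

**Proposition 11.** *Interpret PPCF in the Kleisli category of a linear exponential comonad on a symmetric monoidal closed category, with ground object $R$. Suppose that:*

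1. *some $\iota:R\to I$ satisfies $\iota[\![0]\!]=\mathrm{id}_I$ and $[\![\mathsf{let}\ z=N\ \mathsf{in}\ 0]\!]=[\![0]\!]\,\iota\,[\![N]\!]$ for all $N:\mathcal R$;*
2. *dereliction at $[\![\mathcal R\to\mathcal R]\!]$ has a section $j$;*
3. *the canonical map $R\to((R\multimap I)\multimap I)$ has a retraction $\rho$.*

*Then the interpretation is not fully abstract.*

Condition (3) holds in every $*$-autonomous category with dualising object $I$. The discrete analogues of all three conditions hold in probabilistic coherence spaces.

*Proof.* Define the linear map
$$\ell(f)=\rho\Big(\lambda\kappa.\ \iota\,f\big(j(\lambda x.\,[\![0]\!]\,\kappa(\mathrm{der}\,x))\big)\Big).$$
With $a:{!R}$ free, condition (1) gives $[\![H_a]\!]=\lambda k.\,[\![0]\!]\,\iota\,((\mathrm{der}\,k)\,a)$. Therefore
$$\ell([\![H_a]\!])=\rho(\lambda\kappa.\,\kappa(\mathrm{der}\,a))=\mathrm{der}\,a=[\![a]\!].$$
So applying $[\![M_i]\!]$ to $\ell\circ\mathrm{der}$ gives the denotation of the body of $M_i$ with $FH_a$ replaced by $a$. The first of these two programs diverges and the second returns $0$.

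A fully abstract model would distinguish these two programs, and hence $M_1$ and $M_2$. This contradicts Lemma 9. ∎

### Quasi-Borel predomains

In the category of ω-quasi-Borel spaces [17], interpret $\mathcal R$ by the subprobability measures, ordered setwise, with kernels as random elements. Interpret function types by exponentials. Then $\mathcal R\to\mathcal R$ consists of the ω-continuous maps that send kernels to kernels.

**Proposition 12.** *If $\mathcal C$ contains all Borel functions, this model is not fully abstract at type $(\mathcal R\to\mathcal R)\to\mathcal R$.*

*Proof.* Use Borel codings to regard pairs and sequences as reals. For $a\in[0,1]^{\mathbb N}$, put $g_a(t)=\sum_{i\ge0}a_i(t/2)^i$, and let $\Gamma_a$ be its graph over $[0,1]$. Let
$$G_a=\mathsf{let}\ t=\mathsf{sample}\ \mathsf{in}\ (t,g_a(t)),$$
with law $\mu_a$. Define $M_1',M_2'$ like $M_1,M_2$, with $G_a$ in place of $H_a$ and with $a$ drawn from the product of uniform measures.

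For closed $F$, adequacy in $\mathbf K$ and (2) give s-finite kernels $K_n$ with
$$\mathrm{Op}(FG_a)=\sum_nK_n\mu_a^{\otimes n}.$$
Fix $n$, the samples $t_1,\dots,t_n$, and all $a_i$ with $i>n$. The $n$ values $g_a(t_j)$ are affine in the $n+1$ variables $a_0,\dots,a_n$. So they are constant along all lines in some fixed direction.

An s-finite measure has only countably many atoms. Hence, on each such line, $K_n((t_j,g_a(t_j))_j,\{a\})$ vanishes at all but countably many points. Fubini's theorem gives $\int\mathrm{Op}(FG_a)(\{a\})\,da=0$. As in Lemma 9, $M_1'\simeq M_2'$.

Now let $\mathrm{At}\,\mu$ be the set of atoms of $\mu$, and put
$$\Phi(\mu)=\sum_a\mu(\Gamma_a\setminus\mathrm{At}\,\mu)\,\delta_a.$$
Distinct graphs meet in finite sets, by analyticity. So only countably many terms are nonzero, $\Phi(\mu)$ has mass at most that of $\mu$, and $\Phi(\mu_a)=\delta_a$.

The set $\mathrm{At}\,\mu$ may be replaced by any countable set containing it. Choosing one such set for a whole chain shows that $\Phi$ is monotone and ω-continuous.

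For a kernel $\nu_r$, the function $(r,a)\mapsto\nu_r(\Gamma_a\setminus\mathrm{At}\,\nu_r)$ is Borel. For each $r$ it is nonzero at only countably many $a$. By the Lusin–Novikov theorem, a Borel set with countable sections is a countable disjoint union of graphs of partial Borel functions. So $r\mapsto\Phi(\nu_r)$ is a kernel.

Thus $\Phi$ belongs to the model, and $[\![M_1']\!](\Phi)=0\ne\delta_0=[\![M_2']\!](\Phi)$. ∎

## References

1. G. Barthe, R. Crubillé, U. Dal Lago, F. Gavazzo. On Feller continuity and full abstraction. arXiv:2207.10590.
2. R. Crubillé. Probabilistic stable functions on discrete cones are power series. LICS 2018; arXiv:1805.00512.
3. R. Crubillé. Interpreting De Finetti's theorem in the category of integrable cones. arXiv:2605.15402.
4. V. Danos, T. Ehrhard. Probabilistic coherence spaces as a model of higher-order probabilistic computation. *Inf. Comput.* 209 (2011).
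5. T. Ehrhard, G. Geoffroy. Integration in cones. *Log. Methods Comput. Sci.* 21(1) (2025); arXiv:2212.02371.
6. T. Ehrhard, M. Pagani, C. Tasson. Full abstraction for probabilistic PCF. *J. ACM* 65 (2018); arXiv:1511.01272.
7. T. Ehrhard, M. Pagani, C. Tasson. Measurable cones and stable, measurable functions. POPL 2018; arXiv:1711.09640.
8. G. Geoffroy. Extensional denotational semantics of higher-order probabilistic programs, beyond the discrete case. arXiv:2104.06016.
9. G. Geoffroy, C. Tasson, A. Walch. Characterization of free exponential by finitary approximants. arXiv:2612.05559.
10. M. Hamano. A linear exponential comonad in s-finite transition kernels and probabilistic coherent spaces. arXiv:1909.07589.
11. O. Kammar, S. Katsumata, P. Saville. Fully abstract models for effectful λ-calculi via category-theoretic logical relations. POPL 2022.
12. J. Laird, G. Manzonetto, G. McCusker, M. Pagani. Weighted relational models of typed lambda-calculi. LICS 2013.
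13. F. Lamarche. Proof nets for intuitionistic linear logic: essential nets. INRIA research report, 2008.
14. P.-A. Melliès, N. Tabareau, C. Tasson. An explicit formula for the free exponential modality of linear logic. ICALP 2009.
15. M. Sabok, S. Staton, D. Stein, M. Wolman. Probabilistic programming semantics for name generation. POPL 2021; arXiv:2007.08638.
16. S. Staton. Commutative semantics for probabilistic programming. ESOP 2017.
17. M. Vákár, O. Kammar, S. Staton. A domain theory for statistical probabilistic programming. POPL 2019; arXiv:1811.04196.
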